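\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\Mob}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\PGL}{\mathrm{PGL}_3(\mathbb{R})}
\newcommand{\SO}{\mathrm{SO}(3)}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\begin{document}

\title{Multiply transitive groups of surface homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed $2$-transitive group of homeomorphisms of a closed surface is $n$-transitive for every $n$, unless it is conjugate to the M\"obius group, the extended M\"obius group, or the projective group of the real projective plane. No regularity is assumed of the homeomorphisms, and the group is not assumed to contain a path. As an application, we determine the transitivity of all closed groups of orientation preserving homeomorphisms of the sphere which contain the rotations. The proof uses Hausdorff limits of graphs of group elements to gain control of one point at a time. All but one of its steps are valid in every dimension.
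\end{abstract}

\maketitle

\section*{Introduction}

A group of permutations is \emph{$n$-transitive} if it can carry any $n$ distinct points, in order, to any other $n$ distinct points, and it is \emph{highly transitive} if this holds for all $n$. There are two familiar kinds of $2$-transitive groups of homeomorphisms of closed surfaces. The first kind comes from classical geometry: the M\"obius group $\Mob$ and its extension by complex conjugation are $3$-transitive on $S^2$, and $\PGL$ is $2$-transitive on $\RP$. By a theorem of Tits \cite{Ti,Kr}, these are the only examples that are locally compact in the uniform topology. The second kind consists of highly transitive groups, such as the group of all area preserving homeomorphisms.

The problem we solve is whether any uniformly closed group lies between these two kinds. It is the part concerning multiple transitivity of the classification problem for closed transitive groups of surface homeomorphisms, which was posed by Kwakkel and Tal \cite{KT}. Theorem \ref{T:main} shows that there is no such group.

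\medskip
\noindent\emph{A closed $2$-transitive group of homeomorphisms of a closed connected surface is either highly transitive or conjugate to one of the three classical groups above.}
\medskip

Earlier results in this direction assume that the group is locally compact, that it contains paths, or that it contains a given Lie group. They compare with ours as follows.

\begin{itemize}
\item Following a suggestion of Ghys \cite{Gh}, Giblin and Markovic \cite{GM} classified the closed transitive groups of orientation preserving homeomorphisms of the circle which contain a non-constant path. A main step there is that control of four points along paths gives control of any number of points. In Corollary \ref{C:degrees}, we show that a closed $4$-transitive group on a closed surface is highly transitive, with no hypothesis on paths. On surfaces other than $S^2$ and $\RP$, two points suffice.

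\item Ker\'ekj\'art\'o \cite{Ker} characterized the M\"obius group among continuous groups on the sphere by sharp $3$-transitivity. By Corollary \ref{C:degrees}, it is enough to know that a closed group is $3$-transitive and not $4$-transitive, if orientation reversing M\"obius transformations are allowed in the conclusion.

\item Kwakkel and Tal \cite{KT} proved that a closed group of orientation preserving diffeomorphisms of $S^2$ which properly contains $\SO$ is $3$-transitive, or descends to a $2$-transitive group on $\RP$. Lakatos and Tal \cite{LT} obtained $4$-transitivity for such groups properly containing $\Mob$, and Whittaker \cite{Wh} obtained $3$-transitivity for groups of homeomorphisms properly containing $\PGL$. In Theorem \ref{T:rotations}, we show without differentiability that, apart from three Lie groups, all closed orientation preserving groups containing $\SO$ are highly transitive on $S^2$ or on $\RP$.
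\end{itemize}

If a closed group is not locally compact, then arbitrarily small elements of it squeeze nondegenerate continua towards points. We record such squeezing by a closed relation, called a \emph{collapse}. When the group is $n$-transitive, any $n$ out of $n+1$ given points can be moved at will along a collapse, while the remaining point slides along the same collapse in a way we do not control. We alternate the choice of the uncontrolled point so that one point travels a definite distance and the errors at the others do not accumulate. This leads to $(n+1)$-transitivity.

The topology of the plane enters only in Lemma \ref{L:planar}. The rest of the argument gives a criterion for high transitivity on Peano continua. It bears on Burgess's question whether $n$-homogeneous continua are $(n+1)$-homogeneous, which we do not settle; see Section \ref{S:higher}.

\tableofcontents

\section{The collapses of a group of homeomorphisms}\label{S:collapses}

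In this section and the next, $(X,d)$ is a nondegenerate {\bf Peano continuum}, that is, a compact, connected, locally connected metric space, and $G$ is a subgroup of $\Homeo(X)$ that is closed in the uniform topology. Thus $G$ is a Polish group. We write $X^{(n)}$ for the space of $n$-tuples of distinct points of $X$.

For relations $R,S\subseteq X^2$ we let $R[x]=\{y\colon (x,y)\in R\}$ and $R^{-1}=\{(y,x)\colon (x,y)\in R\}$, and we define the {\bf product}
\[
RS=\{(x,z)\colon (x,y)\in R\text{ and }(y,z)\in S\text{ for some }y\}.
\]
The diagonal is denoted by $\Delta$, and the equivalence relation generated by $R$ is denoted by $\langle R\rangle$. The {\bf width} of $R$ is $|R|=\sup\{d(x,y)\colon (x,y)\in R\}$. For $g\in G$, let $|g|$ be the width of the graph of $g$ and let $g\cdot R=\{(gx,gy)\colon (x,y)\in R\}$. Then
\[
|RS|\leq |R|+|S|\quad\text{and}\quad |g\cdot R|\leq |R|+2|g|.
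\]
The symmetric open sets $V_\varepsilon=\{g\in G\colon |g|<\varepsilon\}$ form a basis at the identity of $G$.

Effros's theorem \cite{Ef} states that if a Polish group acts continuously and transitively on a Polish space, then all orbit maps $g\mapsto gz$ are open. As in Ungar \cite{Un}, we apply it to the spaces $X^{(m)}$, often in the following sequential form.

\begin{itemize}
\item[(E)] If $G$ is $m$-transitive and two sequences $(a^k)$, $(b^k)$ in $X^m$ converge to the same point of $X^{(m)}$, then there are $u_k\in G$ with $|u_k|\to 0$ and $u_ka^k=b^k$ for all large $k$.
\end{itemize}

Hausdorff limits of graphs are a standard way of compactifying groups of homeomorphisms; see \cite{Us}. We use them to make the following definition.

\begin{definition}
A {\bf collapse} is a relation $K=\Gamma\Gamma^{-1}$, where $\Gamma\subseteq X^2$ is the Hausdorff limit of the graphs of a sequence $(s_k)$ in $G$. We denote by $\W$ the set of all finite products of collapses.
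\end{definition}

So two points are $K$-related if they lie in a common {\bf fiber} $\Gamma^{-1}[z]$. Each collapse is closed, reflexive, and symmetric. The relation $g\cdot K$ is the collapse given by the sequence $(s_kg^{-1})$. Hence $\W$ consists of closed reflexive relations, and it is closed under products, inverses, and the action of $G$. By reflexivity, a product of members of $\W$ contains each of its subproducts.

\begin{lemma}\label{L:connected}
For every $W\in\W$ and $x\in X$, the set $W[x]$ is a continuum.
\end{lemma}
\begin{proof}
Let $\Gamma$, $(s_k)$, and $K$ be as in the definition, and let $a,b\in\Gamma^{-1}[z]$. There are $a_k\to a$ and $b_k\to b$ with $s_ka_k\to z$ and $s_kb_k\to z$. As $X$ is a Peano continuum, there are continua $L_k$ containing $s_ka_k$ and $s_kb_k$ with $\diam L_k\to0$. Any Hausdorff limit of a subsequence of $(s_k^{-1}L_k)$ is a continuum in $\Gamma^{-1}[z]$ that contains $a$ and $b$. Thus the fibers are connected, and so is $K[x]$, being the union of the fibers through $x$.

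If $W[x]$ is connected, then so is $(WK)[x]=\bigcup_{y\in W[x]}K[y]$, since $y\in K[y]$. Induction on the number of factors completes the proof.
\end{proof}

\begin{lemma}\label{L:relocate}
Assume that $G$ is transitive. Let $x,a_k\in X$ and let $R_k$ be relations with $|R_k|\to0$. After passing to a subsequence, there are $g_k\in G$ with $g_ka_k=x$ and $|g_k\cdot R_k|\to0$.
\end{lemma}
\begin{proof}
We may assume that $a_k\to a$. By (E), there are $u_k$ with $|u_k|\to0$ and $u_ka_k=a$. Fix $g\in G$ with $ga=x$. Since $g$ is uniformly continuous, $g_k=gu_k$ works.
\end{proof}

\begin{proposition}\label{P:many}
Assume that $G$ is $2$-transitive and not locally compact, and let $\tau>0$.
\begin{enumerate}
\item There is a collapse $K\neq\Delta$ with $|K|<\tau$.
\item There is $\delta>0$ such that every pair $(x,y)$ with $d(x,y)<\delta$ belongs to some $W\in\W$ with $|W|<\tau$.
\end{enumerate}
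\end{proposition}
\begin{proof}
(1) The set $\{g\in G\colon |g|\leq\tau/3\}$ is symmetric and closed in $\Homeo(X)$, and it is not compact. By the Arzel\`a--Ascoli theorem it is not equicontinuous. Taking inverses, we find $s_k$ in this set and points $a_k\to a$, $b_k\to b$ with $a\neq b$ and $d(s_ka_k,s_kb_k)\to0$. Along a subsequence the graphs of $s_k$ converge. The resulting collapse contains $(a,b)$ and has width at most $2\tau/3$.

(2) Fix $a\in X$. By (1) and Lemma \ref{L:relocate}, there are a collapse $K$ with $|K|<\tau/8$ and a point $b\neq a$ with $(a,b)\in K$. By Effros's theorem for $X^{(2)}$, the set
\[
N_a=\{va\colon v\in V_{\tau/8},\ vb=b\}
\]
is an open neighborhood of $a$. Any two points $va$ and $v'a$ of $N_a$ are related, through $b$, by $(v\cdot K)(v'\cdot K)$, which has width less than $3\tau/4$. Take $\delta$ to be a Lebesgue number of the cover $\{N_a\colon a\in X\}$.
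\end{proof}

\section{The criterion for high transitivity}\label{S:criterion}

Theorem \ref{T:criterion} gives three conditions on collapses, each of which forces high transitivity. In Section \ref{S:surfaces} we will see that on a surface one of them always holds.

\begin{theorem}\label{T:criterion}
Assume that no finite set separates $X$, and that $G$ is $2$-transitive and not locally compact. Then $G$ is highly transitive provided that one of the following holds:
\begin{enumerate}
\item[(A)] there are collapses $K\neq\Delta$ of arbitrarily small width such that $K[x]=\{x\}$ for a dense set of $x$;
\item[(B)] there are $W_k\in\W$ with $|W_k|\to0$ and $\inf_k|\langle W_k\rangle|>0$;
\item[(C)] there are $W\in\W$ of arbitrarily small width such that $W[x]$ has non-empty interior for some $x$.
\end{enumerate}
\end{theorem}

The proof is an induction on the degree of transitivity. For the rest of this section we keep the hypotheses in the first sentence of the theorem, we fix $n\geq2$, and we assume that $G$ is $n$-transitive. Tuples in $X^{n+1}$ are written as $t=(t_0,\dots,t_n)$, or as $(x,y)$ with $y=(y_1,\dots,y_n)$. The {\bf separation} of $t$ is $\sep(t)=\min_{i\neq j}d(t_i,t_j)$.

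For a sequence $(g_k)$ in $G$ and a relation $R$, we write $g_k\rightsquigarrow R$ if, for every sequence $(x_k)$ in $X$, all cluster points of the sequence $(x_k,g_kx_k)$ lie in $R$. This property passes to subsequences. By compactness, $g_k\rightsquigarrow R$ implies $\limsup|g_k|\leq|R|$, and
\begin{equation}\label{E:compose}
g_k\rightsquigarrow R\ \text{ and }\ h_k\rightsquigarrow S\quad\Longrightarrow\quad h_kg_k\rightsquigarrow RS.
\end{equation}
A tuple $a$ is {\bf $R$-accessible} from $t$ if $g_kt\to a$ for some sequence $g_k\rightsquigarrow R$. In this case $a_i\in R[t_i]$ for all $i$.

The first lemma describes the basic move. We refer to the index $j$ in it as the {\bf loose index}.

\begin{lemma}\label{L:move}
Let $a\in X^{n+1}$ be $R$-accessible from $t$, and let $W\in\W$ satisfy $\sep(a)>4|W|$. Let $0\leq j\leq n$, and choose $b_i\in W[a_i]$ for all $i\neq j$. Then there is $b_j\in W[a_j]$ such that $b=(b_0,\dots,b_n)$ is $RW$-accessible from $t$.
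\end{lemma}
\begin{proof}
We first treat a single collapse $W=\Gamma\Gamma^{-1}$, given by a sequence $(s_k)$, under the weaker assumption $\sep(a)>2|W|$. Let $g_k\rightsquigarrow R$ with $g_kt\to a$. Below, $i$ ranges over the $n$ indices other than $j$.

Choose $z_i$ with $(a_i,z_i),(b_i,z_i)\in\Gamma$. The points $z_i$ are distinct, because different coordinates of $a$ are not $W$-related. The points $b_i$ are distinct, because $\sep(a)>2|W|$. By Hausdorff convergence, there are $a^k_i\to a_i$ and $b_i^k\to b_i$ with $s_ka^k_i\to z_i$ and $s_kb^k_i\to z_i$. Two applications of (E) give $u_k,v_k\in G$ with $|u_k|,|v_k|\to0$ and, for large $k$,
\[
u_k(g_kt_i)=a^k_i\quad\text{and}\quad v_k(s_ka^k_i)=s_kb^k_i .
\]
Put $h_k=s_k^{-1}v_ks_ku_k$. By \eqref{E:compose}, we have $h_k\rightsquigarrow\Delta\Gamma\Delta\Gamma^{-1}=W$ and $h_kg_k\rightsquigarrow RW$. Moreover, $h_kg_kt_i=b^k_i\to b_i$. Along a subsequence, $h_kg_kt_j$ converges to a point $b_j$. Since $g_kt_j\to a_j$, we have $b_j\in W[a_j]$.

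Now let $W=K_1\cdots K_m$ be a product of collapses. For each $i\neq j$ choose intermediate points witnessing that $(a_i,b_i)\in W$, and apply the previous case $m$ times with the same loose index. Every tuple reached on the way is coordinatewise within $|W|$ of $a$. Its separation therefore exceeds $2|W|\geq2|K_l|$ for all $l$, as needed.
\end{proof}

We say that $(p,q)\in X^{(2)}$ is {\bf $\varepsilon$-free} if
\[
(q,y)\in\overline{V_\varepsilon\,(p,y)}\quad\text{for every }y\in X^n\text{ with }\sep(p,y)>4\varepsilon .
\]
It is important that a single pair serves all these $y$.

\begin{lemma}\label{L:free}
If there are $\varepsilon$-free pairs for arbitrarily small $\varepsilon$, then $G$ is $(n+1)$-transitive.
\end{lemma}
\begin{proof}
The main point is the following claim.

\begin{claim}
For all $t\in X^{(n+1)}$ and all $\eta>0$, the set $V_\eta t$ is somewhere dense.
\end{claim}
\begin{proof}[Proof of Claim]
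Choose $\varepsilon_k$-free pairs $(p_k,q_k)$ with $\varepsilon_k\to0$ and $p_k\to p$. Conjugation by an element of $G$ permutes the neighborhoods of the identity, so the claim for $t$ depends only on the orbit of $t$. We may therefore assume that $t=(p,y)$. Let $\sigma=\min(\eta/4,\sep(t)/8)$. Using (E), fix $k$ such that $\varepsilon_k<\sigma$ and the set
\[
O=\{vq_k\colon v\in V_\sigma,\ vp_k=p\}
\]
is non-empty. This set is open by Effros's theorem for $X^{(2)}$.

Let $v\in V_\sigma$ with $vp_k=p$. The tuple $v^{-1}t=(p_k,v^{-1}y)$ has separation at least $6\sigma>4\varepsilon_k$, so $(q_k,v^{-1}y)\in\overline{V_{\sigma}v^{-1}t}$. Applying $v$, we obtain $O\times\{y\}\subseteq\overline{V_{3\sigma}t}$.

Fix $q\in O$. If $(q',y')$ is close enough to $(q,y)$, then (E) provides $w\in V_\sigma$ with $wy=y'$ and $w^{-1}q'\in O$. Then $(q',y')=w(w^{-1}q',y)\in\overline{V_{4\sigma}t}\subseteq\overline{V_\eta t}$.
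\end{proof}

The rest is a standard category argument; compare \cite[Section 3]{KR}. If an orbit $Gt\subseteq X^{(n+1)}$ were covered by countably many closed nowhere dense sets $F_m$, then one of the closed sets $\{g\colon gt\in F_m\}$ would contain some $gV_\eta$, contrary to the claim. So every orbit is non-meager. Being analytic, it has the Baire property.

Let $U(t)$ be the union of all open subsets of $X^{(n+1)}$ in which $Gt$ is comeager. This set is non-empty and $G$-invariant, and it meets $Gt$. Hence it contains $Gt$. If $t'\in U(t)$, then $Gt$ and $Gt'$ are both comeager in the non-empty open set $U(t)\cap U(t')$, so they are equal. Thus $Gt=U(t)$, and all orbits are open.

Fix $y\in X^{(n)}$. The connected set $(X\setminus\{y_1,\dots,y_n\})\times\{y\}$ lies in a single orbit. By $n$-transitivity, it meets every orbit.
\end{proof}

It remains to produce free pairs.

\begin{proof}[Proof of Theorem \ref{T:criterion}]
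By induction and Lemma \ref{L:free}, it suffices to find an $\varepsilon$-free pair for every sufficiently small $\varepsilon>0$.

The three cases follow a common plan. We first choose $(p,q)$, and then take any $y$ with $\sep(p,y)>4\varepsilon$. We start from a tuple $u_k(p,y)$, where $|u_k|\to0$ and $k$ is so large that $|u_k|<\varepsilon/2$ and $\sep(u_k(p,y))>4\varepsilon$. We then apply Lemma \ref{L:move} finitely many times, with relations whose total product has width at most $\varepsilon/2$. Each tuple on the way has separation greater than $3\varepsilon$, and each relation used has width at most $\varepsilon/2$, so the lemma does apply. The final tuple lies in $\overline{V_\varepsilon(p,y)}$. We need only arrange that it is arbitrarily close to $(q,y)$. In each application, coordinates that are not loose and are not mentioned stay in place.

\medskip
\noindent\emph{Case 1: {\rm(A)} holds.}
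Take $K$ as in (A) with $|K|\leq\varepsilon/2$, and take $(p,q)\in K\setminus\Delta$. Given $y$, choose $c_k\to y_1$ with $K[c_k]=\{c_k\}$. By (E) we may choose $u_k$ with $u_kp=p$ and $u_ky_1=c_k$. Apply Lemma \ref{L:move} to $K$ with loose index $1$, moving $p$ to $q$. The loose coordinate cannot leave $c_k$, so we reach $(q,u_ky)$. These tuples converge to $(q,y)$.

\medskip
\noindent\emph{Case 2: {\rm(B)} holds.}
Replacing $W_k$ by $W_kW_k^{-1}$, we may assume that $W_k$ is symmetric, so that $\langle W_k\rangle=\bigcup_mW_k^m$. Let $\varepsilon<\inf_k|\langle W_k\rangle|$, and let $m_k$ be least with $|W_k^{m_k}|>\varepsilon/4$. For large $k$ we have
\[
|W_k^{m_k}|\leq\varepsilon/4+|W_k|\leq\varepsilon/2 .
\]
Choose $(p_k,q_k)\in W_k^{m_k}$ with $d(p_k,q_k)>\varepsilon/4$, and pass to a subsequence along which these pairs converge to some $(p,q)\in X^{(2)}$.

Given $y$, use (E) to choose $u_k$ with $u_kp=p_k$. Fix a large $k$ and write $W=W_k$, $m=m_k$, and $y'=u_ky$. Let $p_k=x_0,x_1,\dots,x_m=q_k$ satisfy $(x_l,x_{l+1})\in W$. For each $l\leq m$ we find a tuple $a$ that is $W^l$-accessible from $(p_k,y')$ and has the following properties:
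\begin{enumerate}
\item $a_0=x_l$;
\item $a_i\in W[y_i']$ for one index $i\in\{1,2\}$, and $a_r=y'_r$ for all $r\notin\{0,i\}$.
\end{enumerate}
For $l=0$ take $(p_k,y')$. To pass from $l$ to $l+1$, apply Lemma \ref{L:move} to $W$ with loose index $3-i$. Move $x_l$ to $x_{l+1}$ and, using the symmetry of $W$, move $a_i$ back to $y'_i$. The new tuple satisfies (2) with $3-i$ in place of $i$.

For $l=m$ we obtain a tuple within $|W_k|$ of $(q_k,u_ky)$. These tuples converge to $(q,y)$.

\medskip
\noindent\emph{Case 3: {\rm(C)} holds and {\rm(B)} fails.}
The failure of (B) means that
\begin{equation}\label{E:small}
|\langle W\rangle|\to0\quad\text{as}\quad|W|\to0,\ W\in\W .
\end{equation}
Choose $0<\tau<\diam X$ so that $|\langle W\rangle|\leq\varepsilon/2$ for all $W\in\W$ with $|W|<\tau$. By Proposition \ref{P:many}(2) and the connectedness of $X$, any two points are related by a product of members of $\W$, each of width less than $\min(1/k,\tau/4)$. Apply this to two points at distance greater than $\tau/4$, and let $P_k$ be the shortest initial subproduct of width greater than $\tau/4$. Then $|P_k|<\tau/2$. Choose $(p_k,q_k)\in P_k$ with $d(p_k,q_k)>\tau/4$, and pass to a subsequence along which these pairs converge to some $(p,q)\in X^{(2)}$.

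Let $y$ and $\eta>0$ be given. If $U\subseteq W[x]$, then $U^2\subseteq W^{-1}W$. Hence (C), Lemma \ref{L:relocate}, and \eqref{E:small} provide $S\in\W$ and an open neighborhood $U$ of $y_1$ with
\[
U^2\subseteq S,\qquad|S|<\tau/2,\qquad|\langle S\rangle|<\eta .
\]
Use (E) to choose $u_k$ with $u_kp=p_k$. Take $k$ so large that the ball of radius $1/k$ about $u_ky_1$ lies in $U$, and write $y'=u_ky$. Let $P_k=W_1\cdots W_m$ with $|W_l|<1/k$, and let $p_k=x_0,\dots,x_m=q_k$ satisfy $(x_{l-1},x_l)\in W_l$. Starting from $(p_k,y')$, perform the following two moves for $l=1,\dots,m$.
\begin{enumerate}
\item Apply Lemma \ref{L:move} to $W_l$ with loose index $1$, moving $x_{l-1}$ to $x_l$. Coordinate $1$ goes from $y_1'$ to a point of $U$.
\item Apply Lemma \ref{L:move} to $S$ with loose index $2$, moving coordinate $1$ back to $y'_1$. This is possible because $U^2\subseteq S$.
\end{enumerate}
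All relations used are contained in $P_kS$, and $|P_kS|<\tau$. Their total product is thus contained in $\langle P_kS\rangle$, and so it has width at most $\varepsilon/2$. Coordinate $2$ moves only along $S$, so it remains in $\langle S\rangle[y'_2]$. The final tuple is therefore within $\eta$ of $(q_k,u_ky)$. As $\eta$ can be taken arbitrarily small and then $k$ arbitrarily large, $(p,q)$ is $\varepsilon$-free.
\end{proof}

\section{Two-transitive groups on surfaces}\label{S:surfaces}

Throughout this section $\Sigma$ is a compact connected surface without boundary, orientable or not. The {\bf extended M\"obius group} is the group of homeomorphisms of $S^2$ generated by $\Mob$ and complex conjugation.

\begin{theorem}\label{T:main}
Let $G$ be a closed $2$-transitive subgroup of $\Homeo(\Sigma)$. Then either $G$ is highly transitive, or some homeomorphism conjugates $G$ to one of the following:
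\begin{enumerate}
\item the M\"obius group $\Mob$ acting on $S^2$;
\item the extended M\"obius group acting on $S^2$;
\item the projective group $\PGL$ acting on $\RP$.
\end{enumerate}
\end{theorem}

To verify the criterion of Section \ref{S:criterion} we use two classical facts. The boundary bumping theorem says that if a continuum $C$ is not contained in a closed set $B$, then each component of $C\cap B$ meets the boundary of $B$; see \cite[Chapter V]{Na}. Janiszewski's theorem says that if two continua in the plane have disconnected intersection, then their union separates the plane; see \cite[\S 61]{Ku}.

\begin{lemma}\label{L:planar}
If a closed subgroup $G$ of $\Homeo(\Sigma)$ is $2$-transitive and not locally compact, then it satisfies {\rm(A)} or {\rm(C)} of Theorem \ref{T:criterion}.
\end{lemma}
\begin{proof}
Assume that (A) fails and let $\tau>0$. We find $W\in\W$ with $|W|<4\tau$ such that some $W[x]$ has non-empty interior.

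By Proposition \ref{P:many}(1) and the failure of (A), there is a collapse $K$ with $|K|<\tau$ such that $K[x]\neq\{x\}$ for all $x$ in some non-empty open set. The sets $\{x\colon\diam K[x]\geq1/m\}$ are closed. By the Baire category theorem, one of them contains an open disk $D$, which we take to have diameter less than the corresponding $1/m$. Thus
\begin{equation}\label{E:exit}
K[x]\not\subseteq D\quad\text{for all }x\in D .
\end{equation}
Fix a closed disk $B\subseteq D$ and a non-empty open set $U$ whose closure lies in the interior of $B$. Choose $0<\sigma<\tau$ so that $d(U,\partial B)>2\sigma$ and the $\sigma$-neighborhood of $B$ lies in $D$. Let $\delta$ be given by Proposition \ref{P:many}(2) for $\sigma$.

For $x\in U$, let $C_x$ be the component of $x$ in $K[x]\cap B$. By Lemma \ref{L:connected}, \eqref{E:exit}, and boundary bumping, we can choose a point $e(x)\in C_x\cap\partial B$. Divide $U$ into finitely many sets $A$ such that both $A$ and $e(A)$ have diameter less than $\delta$. One of these sets is somewhere dense. Fix this $A$ and a point $x\in A$.

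If $C_{x'}$ meets $C_x$ for every $x'\in A$, then the closed set $(KK)[x]$ contains $A$, and we take $W=KK$. So suppose that $C_x\cap C_{x'}=\emptyset$ for some $x'\in A$. Choose $W_1,W_2\in\W$ of width less than $\sigma$ with $(x,x')\in W_1$ and $(e(x),e(x'))\in W_2$. By Lemma \ref{L:connected} and the choice of $\sigma$,
\[
L_1=W_1[x]\quad\text{and}\quad L_2=W_2[e(x)]
\]
are disjoint continua in $D$. Each of them meets both $C_x$ and $C_{x'}$. Hence $C_x\cup L_1\cup L_2$ is a continuum, and its intersection with $C_{x'}$ is the disjoint union of the non-empty closed sets $L_1\cap C_{x'}$ and $L_2\cap C_{x'}$. By Janiszewski's theorem,
\[
Z=C_x\cup C_{x'}\cup L_1\cup L_2
\]
separates the plane $D$. So there is a non-empty open set $\Omega$ with compact closure in $D$ and with $\partial\Omega\subseteq Z$.

For each $w\in\Omega$, the continuum $K[w]$ leaves $\Omega$ by \eqref{E:exit}, and therefore it meets $Z$. On the other hand, $Z\subseteq(W_1KW_2)[x]$ by construction. Since $K$ is symmetric, $\Omega\subseteq W[x]$ for $W=W_1KW_2K$.
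\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If $G$ is not locally compact, then it is highly transitive by Lemma \ref{L:planar} and Theorem \ref{T:criterion}.

If $G$ is locally compact, then it is also $\sigma$-compact, being Polish. Tits classified the locally compact, $\sigma$-compact groups acting continuously, effectively, and $2$-transitively on a compact space that is not totally disconnected; see \cite{Ti} and \cite[Theorems A, B, and 3.3]{Kr}. They are Lie groups acting in the standard way on spheres and projective spaces, and the entries of the list for which the space has dimension $2$ are exactly (1), (2), and (3).
\end{proof}

The groups (1) and (2) are $3$-transitive and preserve circles, while the group (3) preserves lines. This gives the first corollary below. The second follows by applying Theorem \ref{T:main} to the closure of the group.

\begin{corollary}\label{C:degrees}
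Let $G$ be a closed subgroup of $\Homeo(\Sigma)$.
\begin{enumerate}
\item If $G$ is $2$-transitive and not $3$-transitive, then it is conjugate to $\PGL$.
\item If $G$ is $3$-transitive and not $4$-transitive, then it is conjugate to the M\"obius group or to the extended M\"obius group.
\item If $G$ is $4$-transitive, or if $G$ is $2$-transitive and $\Sigma$ is neither $S^2$ nor $\RP$, then $G$ is highly transitive.
\end{enumerate}
\end{corollary}

\begin{corollary}
Let $H$ be any $2$-transitive group of homeomorphisms of $\Sigma$. Then either $H$ is conjugate to a subgroup of the extended M\"obius group or of $\PGL$, or for every $n$ all orbits of $H$ in $\Sigma^{(n)}$ are dense.
\end{corollary}

\section{The extensions of the rotation group}\label{S:rotations}

In Theorem \ref{T:rotations} we apply Theorem \ref{T:main} to the groups studied in \cite{KT}, for which $2$-transitivity is not given in advance. Here $d$ is the angular metric on the unit sphere $S^2$, and $\mathrm{SL}_3(\mathbb{R})$ acts on $S^2$ through its action on rays.

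\begin{theorem}\label{T:rotations}
Let $G$ be a closed group of orientation preserving homeomorphisms of $S^2$ that contains $\SO$. Then exactly one of the following holds:
\begin{enumerate}
\item $G$ is equal to $\SO$, $\Mob$, or $\mathrm{SL}_3(\mathbb{R})$;
\item $G$ is highly transitive on $S^2$;
\item $G$ commutes with the antipodal map and is highly transitive on $\RP$.
\end{enumerate}
\end{theorem}

Given $g\in\Homeo(S^2)$, we call $s\in[0,\pi]$ {\bf rigid} if $d(gx,gy)$ takes a single value, denoted by $s'$, on the pairs with $d(x,y)=s$. The following lemma is a variant of the Beckman--Quarles theorem \cite{BQ}, and it uses the rhombus construction familiar from that subject. The case $s'=s$ appears in \cite{KT}.

\begin{lemma}\label{L:rigid}
If some $s\in(0,\pi)$ is rigid for $g\in\Homeo(S^2)$, then $g$ is an isometry.
\end{lemma}
\begin{proof}
The rigid numbers form a closed set. The pairs at distance $s$ form a connected set, so $s$ is rigid as soon as $d(gx,gy)$ takes finitely many values on them. Let $C(x,s)$ be the circle of radius $s$ about $x$. If $s\in(0,\pi)$ is rigid, then $g$ embeds $C(x,s)$ in $C(gx,s')$. Hence $s'\in(0,\pi)$ and $gC(x,s)=C(gx,s')$.

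Let $s,t\in(0,\pi)$ be rigid, and suppose that $u\in(0,\pi)$ is one of the numbers
\begin{equation}\label{E:tangent}
s+t,\qquad|s-t|,\qquad2\pi-s-t .
\end{equation}
If $d(x,z)=u$, then $C(x,s)$ and $C(z,t)$ meet in exactly one point. So do their images, and thus $d(gx,gz)$ is one of $s'+t'$, $|s'-t'|$, $2\pi-s'-t'$. It follows that $u$ is rigid.

Let $r<\pi$ be the infimum of the positive rigid numbers. It is itself rigid, and we go through its possible values.

If $r=0$, then taking sums in \eqref{E:tangent} shows that the rigid numbers are dense, so all numbers are rigid. The function $s\mapsto s'$ is continuous and injective with $0'=0$, hence increasing. For small $s,t$ this leaves only the possibility $(s+t)'=s'+t'$, so $s'=\lambda s$ near $0$. Then $g$ multiplies lengths of paths, and therefore all distances, by $\lambda$. Since $g$ is onto, $\lambda=1$.

If $0<r<\pi/2$, let $h$ be the height of an equilateral triangle of side $r$. From $\cos h=\cos r/\cos(r/2)$ we get $r<2h<2r$. Any two points at distance $2h$ are the apexes of two such triangles with a common base. Their images are the distinct apexes of two equilateral triangles of side $r'$ with a common base, so $2h$ is rigid. By \eqref{E:tangent}, so is $2h-r\in(0,r)$, a contradiction.

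If $\pi/2<r<2\pi/3$, then \eqref{E:tangent} shows that $2\pi-2r$, and then $2\pi-3r\in(0,r)$, are rigid. If $r>2\pi/3$, then $2\pi-2r\in(0,r)$ is rigid. Both cases are impossible.

If $r=\pi/2$, then $C(x,r)=C(-x,r)$ forces $g(-x)=-gx$ and $r'=\pi/2$. So $g$ induces a collineation of $\RP$ that preserves orthogonality. By the fundamental theorem of projective geometry, this collineation is given by a linear map, which can then be scaled to an orthogonal map $L$. By continuity, $g=\pm L$.

Finally, if $r=2\pi/3$, then the tangency argument with $s=t=u=r$ gives $r'=2\pi/3$. Hence every coordinate function $f$ of $g$ satisfies
\[
f(x)+f(y)+f(z)=0\quad\text{for all }x,y,z\in S^2\text{ with }x+y+z=0 .
\]
The continuous solutions of this equation form a closed rotation invariant space, which is the closed span of the spaces of spherical harmonics that it contains. In each even degree there is a harmonic that is a non-zero constant on the equator. In each odd degree at least $3$ there is one that restricts to $\cos3\theta$ on the equator. None of these is a solution, so only degree $1$ occurs. Thus $g$ is linear, and therefore an isometry.
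\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rotations}]
The three alternatives clearly exclude each other. Assume that $G\neq\SO$, and fix $g\in G$ that is not an isometry. By Lemma \ref{L:rigid}, for each $s\in(0,\pi)$ the values of $d(gx,gy)$ on pairs at distance $s$ fill a nondegenerate interval. As $\SO$ is transitive on pairs at any given distance, the $G$-orbit of a pair at distance $s$ has non-empty interior, and so it is open. By connectedness, all pairs at distances in $(0,\pi)$ lie in one orbit. Hence either $G$ is $2$-transitive, or it preserves the set of antipodal pairs.

In the second case $G$ commutes with the antipodal map. Every homeomorphism of $\RP$ has exactly one orientation preserving lift to $S^2$, and this identifies $G$ with a closed $2$-transitive subgroup of $\Homeo(\RP)$.

By Theorem \ref{T:main}, either (2) or (3) holds, or $\varphi G\varphi^{-1}=L$ for a homeomorphism $\varphi$, where $L$ is $\Mob$ on $S^2$ or $\PGL$ on $\RP$. Every compact subgroup of $L$ is conjugate in $L$ to a subgroup of $\SO$, and every continuous automorphism of $\SO$ is inner. After composing $\varphi$ with an element of $L$, we may thus assume that $\varphi$ commutes with $\SO$. Then $\varphi(x)$ is fixed by all rotations fixing $x$. So $\varphi$ is the identity or, on $S^2$, the antipodal map. Both normalize $L$, so $G=L$. The orientation preserving lift of $\PGL$ to $S^2$ is $\mathrm{SL}_3(\mathbb{R})$, and (1) follows.
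\end{proof}

\section{The higher dimensional case}\label{S:higher}

Theorem \ref{T:criterion} places no restriction on the dimension of $X$. We record a consequence of it whose hypothesis involves only one sequence of group elements.

\begin{theorem}\label{T:higher}
Let $X$ be a Peano continuum that is not separated by any finite set, and let $G$ be a closed $2$-transitive subgroup of $\Homeo(X)$. Suppose that a sequence $(s_k)$ in $G$ converges uniformly to a non-injective map $f$. If some fiber of $f$ has non-empty interior, or if $f^{-1}(f(x))=\{x\}$ for a dense set of $x$, then $G$ is highly transitive.
\end{theorem}
\begin{proof}
We have $|s_ks_j^{-1}|\to0$ as $j,k\to\infty$. For fixed $j$, the sequence $(s_ks_j^{-1})_k$ converges uniformly to the non-injective map $fs_j^{-1}$, so it has no cluster point in $G$. Hence $G$ is not locally compact.

The collapse given by $(s_k)$ is $K=\{(x,y)\colon f(x)=f(y)\}$, and
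\[
|s_j\cdot K|\leq2\sup_x d(s_jx,f(x))\to0 .
\]
The collapses $s_j\cdot K$ witness (C) under the first hypothesis on $f$, and (A) under the second.
\end{proof}

Burgess asked whether every $n$-homogeneous continuum, with $n\geq 2$, is $(n+1)$-homogeneous; see Problem 84 of the continuum theory list in \cite{Pe}. Ungar \cite{Un} proved that $2$-homogeneous continua are Peano continua, and that for continua other than the circle $n$-homogeneity is the same as $n$-transitivity of $\Homeo(X)$. Kennedy \cite{Ke} gave a positive answer for $2$-homogeneous continua that admit a non-trivial homeomorphism fixing a non-empty open set pointwise. Theorems \ref{T:criterion} and \ref{T:higher} give sufficient conditions which do not ask for such a homeomorphism.

We do not know whether one of (A), (B), (C) holds for every closed $2$-transitive group that is not locally compact, even on $3$-manifolds. The proof of Lemma \ref{L:planar} breaks down there, because the set $Z$ need not separate $D$. A positive answer for all Peano continua would extend the dichotomy of Theorem \ref{T:main} to all closed manifolds of dimension at least $2$, and would also answer Burgess's question.

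\end{document}
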